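\documentclass[leqno,twoside,11pt]{amsart}

\usepackage{amssymb,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\dn}{d^\nabla}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Rigidity below the exponent $2/3$]
{The rigidity of $\C^{1,\alpha}$ hypersurfaces\\ below the exponent $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\begin{abstract}
We consider solutions of class $\C^{1,\alpha}$ to the system:
$$(\nabla u)^T\nabla u=g,\qquad u:S\longrightarrow\R^{n+1},$$
where $g$ is the metric of a smooth connected hypersurface $S\subset\R^{n+1}$.
We prove that every solution is a rigid motion, provided that $n\geq 4$, the
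second fundamental form of $S$ is definite, and:
$$\alpha>\frac12+\frac{1}{4\lfloor n/2\rfloor+2}.$$
This bound equals $3/5$ for $n=4,5$ and tends to the conjectured threshold $1/2$
as $n\to\infty$. Earlier rigidity theorems stop at Borisov's exponent $2/3$.

The result is local, and convexity may be replaced by a rank condition. It
follows that the Nash-Kuiper theorem fails in the above range on every closed
hypersurface. We also obtain the rigidity of generic closed hypersurfaces, and a
stability theorem in thin shells which is uniform in their thickness.
\end{abstract}

\section{Introduction}

This paper is about the rigidity of solutions to the system:
\begin{equation}\label{iso}
(\nabla u)^T\nabla u=g,\qquad u:S\longrightarrow\R^{n+1},
\end{equation}
in the regularity class $\C^{1,\alpha}$. Here $S$ is a smooth hypersurface in
$\R^{n+1}$ and $g$ is its induced metric. Restrictions of rigid motions solve
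(\ref{iso}), and the question is whether anything else does.

The linearisation of (\ref{iso}) at the identity reads $D(v)=0$, with $D(v)$ the
symmetric tangential gradient. Its tangent solutions are the Killing fields.
Lewicka and M\"uller \cite{LM} identified these fields as the obstruction to a
uniform Korn-Poincar\'e inequality in thin shells around $S$, and asked
\cite[Remark 3.2]{LM} to what extent the intrinsic isometries of $S$ come from
ambient ones. For $n\geq3$ and smooth maps, much is known. The Beez-Killing
theorem \cite[vol.~5]{Spivak} gives rigidity when the second fundamental form
has rank at least $3$, and all Killing fields of a closed hypersurface are
ambient \cite{MT}. However, limits of deformations of thin shells need not be
twice differentiable. One therefore wants to know how much regularity the
rigidity really requires.

Nash and Kuiper \cite{Nash,Kuiper} showed that $\C^1$ is not enough: every short
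immersion is a uniform limit of $\C^1$ solutions to (\ref{iso}). The same
flexibility holds in $\C^{1,\alpha}$ for small $\alpha$ \cite{CDS}. Locally, it
has now been proved for $\alpha<1/3$ when $n=2$ \cite{CHI}, and for
$\alpha<1/(2n-1)$ in general \cite{Inauen}. A recent survey of these exponents
is in \cite{LL}.

In the opposite direction, Borisov \cite{Borisov} proved in the late 1950s that
closed surfaces of positive curvature are rigid for $\alpha>2/3$. A short proof
was given in \cite{CDS}. Later work reached spaces at the endpoint, namely the
little H\"older space $c^{1,2/3}$ \cite{DP,Pakzad} and
$\C^1\cap W^{1+2/3,3}$ \cite{NN}. In even dimension $n$, the argument of
\cite{CDS} was extended in \cite{BO} for $\alpha>n/(n+1)$. The value $1/2$ has
been proposed as the true threshold \cite{Gromov,DI}, and it is critical for
certain boundary value problems \cite{DI,CI}. We know of no earlier theorem, in
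any dimension, that gives the rigidity of a hypersurface for an exponent below
$2/3$.

\medskip

We prove such a theorem in every dimension $n\geq4$. For strictly convex
hypersurfaces our exponent is at most $\frac12+\frac1{2n}$. Hence, {\em for each
$\alpha>1/2$, rigidity holds in all sufficiently high dimensions}. We do not
improve on $2/3$ when $n=2$ or $n=3$, and we do not reach $1/2$ in any fixed
dimension.

The starting point is the identity behind Korn's inequality, used in
\cite[Appendix B]{LM}: second derivatives of a vector field are combinations of
first derivatives of its symmetric gradient. It implies that the Hessian of a
mollified solution is large in one direction only, the normal one. Its minors
of high order are therefore small. Counting weights of differential forms in
this way goes back to Gromov's work on H\"older maps into Carnot groups
\cite{GromovCC}, and we treat the minors as distributional Jacobians, in the
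spirit of \cite{BN}. The new part of the argument is a descent, driven by the
curvature of $S$, from the vanishing of minors of order $m+1$ to the vanishing
of those of order $m$.

\section{The main theorems}

Let $S\subset\R^{n+1}$ be a smooth connected hypersurface, not necessarily
closed. We write $\vec n$ for a local unit normal and $\Pi$ for the second
fundamental form, so that the covariant Hessian of the inclusion is
$\Pi\,\vec n$. A rigid motion is a map $z\mapsto Oz+c$ with $O\in O(n+1)$ and
$c\in\R^{n+1}$. Fix an integer $k\geq3$ and set:
$$\alpha_k=\frac{k}{2k-1}.$$
We will work under either of the following hypotheses:
\begin{itemize}
\item[{\bf (H1)}] At every point, $\Pi$ is semidefinite and $\rank\Pi\geq 2k-2$.
\item[{\bf (H2)}] At every point, $\rank\Pi\geq 2k-1$.
\end{itemize}
Passing to a hyperplane lowers the rank of a symmetric form by at most $2$, and
by at most $1$ if the form is semidefinite. So each hypothesis implies:
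\begin{equation}\label{rk}
\rank \Pi_{|H}\geq 2k-3\qquad\mbox{for every $x\in S$ and every hyperplane }H\subset T_xS,
\end{equation}
and this is all that the proof uses.

\begin{theorem}\label{th1}
Assume {\bf (H1)} or {\bf (H2)}, and let $\alpha\in(\alpha_k,1)$. Then every
solution $u\in\C^{1,\alpha}_{loc}(S,\R^{n+1})$ of (\ref{iso}) is the restriction
of a rigid motion.
\end{theorem}

For closed hypersurfaces, this has the following consequences.

\begin{theorem}\label{th2}
Let $S$ be closed and let $u\in\C^{1,\alpha}(S,\R^{n+1})$ solve (\ref{iso}).
\begin{itemize}
\item[(i)] Assume that $n\geq4$ and:
$$\alpha>\frac12+\frac1{4\lfloor n/2\rfloor+2}.$$
Then $u$ is a rigid motion on each component of the nonempty open set where
$\Pi$ is definite. In particular, closed convex hypersurfaces of positive
curvature are rigid in $\C^{1,\alpha}$. Moreover, for every closed $S$, the short
embedding $x\mapsto x/2$ is not a uniform limit of $\C^{1,\alpha}$ solutions.
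\item[(ii)] Assume that $n\geq6$ and:
$$\alpha>\frac12+\frac1{4\lfloor n/2\rfloor-2}.$$
If $S$ is the image of an embedding from a certain residual set in the
$\C^\infty$ topology, then $u$ is a rigid motion.
\end{itemize}
\end{theorem}

The last theorem is a nonlinear, qualitative counterpart of the uniform
Korn-Poincar\'e inequality. It needs no boundary conditions. For a closed $S$,
let $h_0\in(0,1)$ be smaller than the width of a tubular neighbourhood, and put:
$$S^h=\{x+t\vec n(x);~x\in S,~|t|<h\},\qquad 0<h\leq h_0.$$

\begin{theorem}\label{th3}
Let $S$ be closed, and assume that {\bf (H1)} or {\bf (H2)} holds on a connected,
open and dense subset of $S$. Let $\alpha\in(\alpha_k,1)$. For all
$K,\epsilon>0$ there exists $\delta>0$, independent of $h$, with the following
property. If $y\in\C^{1,\alpha}(S^h,\R^{n+1})$ satisfies:
$$\sup_{z\neq z'}\frac{|\nabla y(z)-\nabla y(z')|}{|z-z'|^\alpha}\leq K,\qquad
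\fint_{S^h}\big|(\nabla y)^T\nabla y-\mathrm{Id}\big|^2\leq\delta,$$
then $y_{|S}$ lies within distance $\epsilon$ of a rigid motion in $\C^1(S)$.
\end{theorem}

\section{Remarks and an outline of proofs}

\begin{remark}
The exponent in Theorem \ref{th2} (i) is $3/5$ for $n=4,5$, it is $4/7$ for
$n=6,7$, and $5/9$ for $n=8,9$. Theorem \ref{th1} is local and allows $\Pi$ to be
indefinite. Its proof uses neither the Brouwer degree nor Pogorelov's theory of
surfaces of bounded extrinsic curvature, on which the arguments in
\cite{CDS,BO,NN} rely.
\end{remark}

\begin{remark}
We do not claim that $\alpha_k$ is optimal. The dimension enters through the
relation (\ref{o3}) below, which is an identity between forms of degree $m+2$.
It is void for $m\geq n-1$, so the descent cannot start at an arbitrarily high
order.
\end{remark}

\medskip

\noindent{\bf An outline of the proof of Theorem \ref{th1}.}

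Let $u_\ell$ be the mollification of $u$ at scale $\ell$. For a tangent vector
$\xi$, consider the $\R^{n+1}$-valued one-form
$\theta_\ell=\nabla^2u_\ell(\cdot,\xi)$. Its normal part is of order
$\ell^{\alpha-1}$, while its tangential part is of order $\ell^{2\alpha-1}$
(Theorem \ref{approx}). Let $P^m_\ell$ collect the exterior products of $m$
components of $\theta_\ell$. These are minors of order $m$, in which the normal
direction can occur only once. Thus:
\begin{equation}\label{o1}
|P^m_\ell|\leq C\ell^{(2m-1)\alpha-m}.
\end{equation}
Each $P^m_\ell$ converges to a distribution $P^m$ (Lemma \ref{lem_lim}). We have
$P^1=\nabla^2u$, and (\ref{o1}) gives $P^k=0$ when $\alpha>\alpha_k$.

The Ricci identity links consecutive orders. Schematically:
\begin{equation}\label{o2}
\dn P^{m+1}=\rho\wedge P^m,
\end{equation}
where $\rho$ is built from $\nabla u$ and the curvature of $g$. If $P^{m+1}=0$,
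we obtain:
\begin{equation}\label{o3}
\rho\wedge P^m=0,\qquad \nabla^2u(\cdot,\xi)\wedge P^m=0.
\end{equation}
In general, the first relation does not force $P^m=0$ algebraically. Together
with the symmetries of $P^m$ (Lemma \ref{lem_constr}), it does imply that no
nonzero covector $\zeta$ satisfies $\zeta\wedge P^m=0$ unless $P^m=0$ (Lemma
\ref{lem_alg}). We use this fact twice. First, it makes the equation for
$\dn P^m$ elliptic, so that $P^m$ is H\"older continuous. Second, on the open set
where $P^m\neq0$, it makes the second relation in (\ref{o3}) a linear elliptic
system for $u$. There $u$ is of class $\C^2$, and so $P^m=0$ after all, provided
that $m\geq2$. Descending to $m=1$, we find that $u\in\C^2$ everywhere, and the
classical argument applies.

\section{Examples where rigidity fails}

\begin{example}
Theorems \ref{th1} and \ref{th3} are false for small $\alpha$, even on the round
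sphere. By \cite{CDS}, for small $\alpha>0$ any closed $S$ carries a solution
$u\in\C^{1,\alpha}$ uniformly close to $x\mapsto x/2$. Let $\nu$ be its unit
normal. The Whitney extension theorem gives $y\in\C^{1,\alpha}(S^{h_0})$ with
$y=u$ and $(\nabla y)\vec n=\nu$ on $S$. Then
$|(\nabla y)^T\nabla y-\mathrm{Id}|\leq Ch^\alpha$ in $S^h$, while $y_{|S}$ stays
away from the rigid motions.
\end{example}

\begin{example}
It is not enough to impose the rank condition on an open dense set. Let $S$ be
the graph of $(1-|x|^2)^2$ over a thin neighbourhood of the unit sphere in
$\R^n$. Then $\Pi$ has rank $n$ away from $\{|x|=1\}$, and $S$ is tangent to
$\R^n\times\{0\}$ along this set. Reflecting the part $\{|x|<1\}$ across
$\R^n\times\{0\}$ produces a $\C^{1,1}$ solution which is not a rigid motion.
\end{example}

\section{An approximation of $\nabla^2u$}\label{sec_approx}

Until the end of section \ref{sec_alg} we work in a chart, which identifies a
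piece of $S$ with the ball $B_3\subset\R^n$. We assume that $1/2<\alpha<1$ and
that $u\in\C^{1,\alpha}(\bar B_3,\R^{n+1})$ satisfies
$\partial_iu\cdot\partial_ju=g_{ij}$. Let $\nu\in\C^\alpha$ be a unit normal to
$u$. The Christoffel symbols of $g$ are $\Gamma^l_{ij}$ and $\Gamma_{l,ij}$, and
the covariant Hessian is:
$$\nabla^2_{ij}f=\partial_i\partial_jf-\sum_l\Gamma^l_{ij}\partial_lf.$$
All estimates are stated for $x\in B_1$ and $0<\ell\leq1$. The constants $C$ may
depend on $g$ and $u$, but not on $x$ or $\ell$.

For $\psi\in\C_c^\infty(B_1)$ let $\psi_\ell=\ell^{-n}\psi(\cdot/\ell)$. Fix an
even $\varphi\in\C_c^\infty(B_1)$ with $\int\varphi=1$, and define:
$$u_\ell=u*\varphi_\ell,\qquad \dot u_\ell=\frac{\partial u_\ell}{\partial\ell}.$$
We call a family of vectors $w=w_\ell(x)\in\R^{n+1}$ {\em almost normal} if:
$$|w|\leq C\ell^{\alpha-1}\qquad\mbox{and}\qquad
|w\cdot\partial_lu(x)|\leq C\ell^{2\alpha-1}\quad\mbox{for } l=1,\ldots,n.$$
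In the exterior product of $m$ such vectors, at most one factor contributes its
normal part. Hence:
\begin{equation}\label{wedge}
|w_1\wedge\ldots\wedge w_m|\leq C\ell^{\alpha-1+(m-1)(2\alpha-1)}
=C\ell^{(2m-1)\alpha-m}\leq C\ell^{\alpha-1}.
\end{equation}

\begin{theorem}\label{approx}
The vectors $\nabla^2_{ij}u_\ell$ and $\partial_i\dot u_\ell$ are almost normal.
\end{theorem}

\begin{proof}
{\bf 1.} We first show that for every $\psi\in\C_c^\infty(B_1)$:
\begin{equation}\label{tang}
\begin{split}
&|\partial_i\partial_j(u*\psi_\ell)(x)|\leq C\ell^{\alpha-1},\\
&\Big|\partial_lu(x)\cdot\partial_i\partial_j(u*\psi_\ell)(x)
-\Gamma_{l,ij}(x)\int\psi\Big|\leq C\ell^{2\alpha-1}.
\end{split}
\end{equation}
The first bound holds because $\int\partial_i\psi_\ell=0$ and
$\partial_ju\in\C^\alpha$. For the second, fix $x$ and define $v:B_3\to\R^n$ by
$v_l(z)=\partial_lu(x)\cdot u(z)$. Its Euclidean symmetric gradient $E$ satisfies:
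$$2E_{ij}(z)=g_{ij}(z)+g_{ij}(x)
-\big(\partial_iu(z)-\partial_iu(x)\big)\cdot\big(\partial_ju(z)-\partial_ju(x)\big),$$
and the last term is bounded by $C|z-x|^{2\alpha}$. We convolve the identity:
$$\partial_i\partial_jv_l=\partial_iE_{jl}+\partial_jE_{il}-\partial_lE_{ij}$$
with $\psi_\ell$ and evaluate at $x$. This gives:
$$\big|\partial_lu(x)\cdot\partial_i\partial_j(u*\psi_\ell)(x)
-(\Gamma_{l,ij}*\psi_\ell)(x)\big|\leq C\ell^{2\alpha-1}.$$
Since $\Gamma_{l,ij}$ is smooth and $\ell\leq\ell^{2\alpha-1}$, (\ref{tang}) follows.

\medskip

{\bf 2.} Take $\psi=\varphi$ in (\ref{tang}) and note that
$|\partial_lu\cdot\partial_qu_\ell-g_{lq}|\leq C\ell^\alpha\leq C\ell^{2\alpha-1}$.
The Christoffel terms cancel, so $\nabla^2_{ij}u_\ell$ is almost normal. Next,
with $\psi^j(z)=z_j\varphi(z)$ we have
$\partial_\ell\varphi_\ell=-\sum_j\partial_j(\psi^j_\ell)$, and thus:
$$\partial_i\dot u_\ell=-\sum_j\partial_i\partial_j(u*\psi^j_\ell).$$
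As $\int\psi^j=0$, the second claim follows from (\ref{tang}) as well.
\end{proof}

\section{The key estimates}\label{sec_key}

We use differential forms on $B_1$ whose coefficients are polynomials in an
auxiliary tangent vector $\xi\in\R^n$. On such forms, the covariant exterior
derivative is:
$$\dn=\sum_idx^i\wedge\Big(\frac{\partial}{\partial x^i}
-\sum_{j,l}\Gamma^l_{ij}\,\xi^j\frac{\partial}{\partial\xi^l}\Big).$$
It obeys the graded Leibniz rule, and it annihilates both the function
$g(\xi,\xi)$ and the one-form $g(\xi,\cdot)$. Write
$\partial_\xi=\sum_j\xi^j\partial_j$ and define the $\R^{n+1}$-valued forms:
$$\theta_\ell=\dn\partial_\xi u_\ell=\sum_{i,j}\xi^j\,\nabla^2_{ij}u_\ell\,dx^i,
\qquad \rho_\ell=\dn\theta_\ell.$$
By the Ricci identity, $\rho_\ell(X,Y)=-du_\ell\big(R(X,Y)\xi\big)$, where $R$ is
the curvature tensor of $g$. So $\rho_\ell$ contains only first derivatives of
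$u_\ell$. Let $\theta$ and $\rho$ be the corresponding expressions for $u$. In the
notation of Appendix A, $\theta\in\C^{\alpha-1}$, and $\rho_\ell\to\rho$ boundedly
in $\C^\alpha$. Writing $\Pi\xi$ for the one-form $\Pi(\xi,\cdot)$, the Gauss
equation of $S$ yields:
\begin{equation}\label{gauss}
\nu\cdot\rho=0,\qquad \partial_Xu\cdot\rho=-g\big(R(\cdot,\cdot)\xi,X\big)
=\Pi\xi\wedge\Pi X.
\end{equation}

For $m\geq1$ and $a_1,\ldots,a_m\in\R^{n+1}$, we define:
$$P^m_\ell[a_1,\ldots,a_m]=(a_1\cdot\theta_\ell)\wedge\ldots\wedge(a_m\cdot\theta_\ell),$$
and we set $P^0_\ell=P^0=1$. The field $P^m_\ell$ takes values in a finite
dimensional space $\mathcal V^m$. An element $p\in\mathcal V^m$ is an alternating
$m$-linear function of $a_1,\ldots,a_m$, whose values are $m$-covectors on $\R^n$
depending on $\xi$ as homogeneous polynomials of degree $m$. For constant vectors
$a_j$, with a hat denoting omission, the Leibniz rule gives:
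\begin{equation}\label{dP}
\dn P^{m+1}_\ell[a_0,\ldots,a_m]=\sum_{j=0}^m(-1)^j(a_j\cdot\rho_\ell)\wedge
P^m_\ell[a_0,\ldots,\hat a_j,\ldots,a_m],
\end{equation}
\begin{equation}\label{prod}
\begin{split}
P^{m+1}_\ell[a_0,\ldots,a_m]=~&\dn\big((a_0\cdot\partial_\xi u_\ell)\,
P^m_\ell[a_1,\ldots,a_m]\big)\\
&-(a_0\cdot\partial_\xi u_\ell)\,\dn P^m_\ell[a_1,\ldots,a_m].
\end{split}
\end{equation}

\begin{lemma}\label{lem_lim}
For every $m\geq1$, as $\ell\to0$, the fields $P^m_\ell$ converge boundedly in
$\C^{\alpha-1}$ to a limit $P^m$. Moreover:
\begin{itemize}
\item[(i)] $P^1[a]=a\cdot\theta$, and $P^k=0$ if $\alpha>\alpha_k$.
\item[(ii)] $\dn P^m\in\C^{\alpha-1}$, and (\ref{dP}), (\ref{prod}) hold with the
subscript $\ell$ removed.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf 1.} The coefficients of $P^m_\ell[a_1,\ldots,a_m]$ are determinants:
$$\det[a_i\cdot w_j]=\langle a_1\wedge\ldots\wedge a_m,\,w_1\wedge\ldots\wedge w_m\rangle.$$
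For $|\xi|\leq1$, the vectors $w_j$ are almost normal by Theorem \ref{approx}. So
(\ref{wedge}) gives:
\begin{equation}\label{size}
|P^m_\ell|\leq C\ell^{(2m-1)\alpha-m}\leq C\ell^{\alpha-1}.
\end{equation}
In particular, $P^k_\ell\to0$ uniformly when $\alpha>\alpha_k$.

\medskip

{\bf 2.} Since $\partial_\ell\theta_\ell=\dn\partial_\xi\dot u_\ell$, we have
$\partial_\ell P^m_\ell=\dn W_\ell-Z_\ell$, where:
\begin{equation*}
\begin{split}
W_\ell[a_1,\ldots,a_m]&=\sum_j(-1)^{j-1}(a_j\cdot\partial_\xi\dot u_\ell)\,
P^{m-1}_\ell[a_1,\ldots,\hat a_j,\ldots,a_m],\\
Z_\ell[a_1,\ldots,a_m]&=\sum_j(-1)^{j-1}(a_j\cdot\partial_\xi\dot u_\ell)\,
\dn P^{m-1}_\ell[a_1,\ldots,\hat a_j,\ldots,a_m].
\end{split}
\end{equation*}
The coefficients of $W_\ell$ are again determinants of $m$ almost normal vectors,
one of which is $\partial_\xi\dot u_\ell$. We have $Z_\ell=0$ if $m=1$. For
$m\geq2$, by (\ref{dP}), the coefficients of $Z_\ell$ are sums of determinants of
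$m-1$ almost normal vectors and one bounded vector coming from $\rho_\ell$. Hence
(\ref{wedge}) implies $|W_\ell|+|Z_\ell|\leq C\ell^{\alpha-1}$. Integrating in
$\ell$, we get for $0<\ell\leq r\leq1$:
\begin{equation}\label{cauchy}
P^m_r-P^m_\ell=\dn W-Z,\qquad\mbox{with } |W|+|Z|\leq Cr^\alpha.
\end{equation}
Thus $P^m_\ell$ converges in the sense of distributions. Let
$\chi\in\C_c^\infty(B_1)$. Applying (\ref{size}) to $P^m_r$, and using
(\ref{cauchy}) with $r=\max\{\ell,2^{-j-1}\}$, we bound the Littlewood-Paley
blocks:
$$\|\Delta_j(\chi P^m_\ell)\|_{L^\infty}\leq C2^{j(1-\alpha)}.$$
This proves the bounded convergence, and (i).

\medskip

{\bf 3.} By (\ref{dP}) and Lemma \ref{lem_prod}, the forms $\dn P^m_\ell$ also
converge boundedly in $\C^{\alpha-1}$. The same lemma allows us to pass to the
limit in every product in (\ref{dP}) and (\ref{prod}).
\end{proof}

At a point $x\in B_1$, consider the following linear conditions on
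$p\in\mathcal V^m$. They are required for all $\xi$, all indices
$i_1,\ldots,i_m$ and all vectors $a_j$:
\begin{align}
&p[\partial_{i_1}u,\ldots,\partial_{i_m}u]=0,\label{c1}\\
&p[\partial_\xi u,a_2,\ldots,a_m]=0,\label{c2}\\
&\sum_i dx^i\wedge p[\partial_iu,a_2,\ldots,a_m]=0,\label{c3}\\
&\sum_i dx^i\wedge\frac{\partial p}{\partial\xi^i}=0,\label{c4}\\
&\sum_{j=0}^m(-1)^j(a_j\cdot\rho)\wedge p[a_0,\ldots,\hat a_j,\ldots,a_m]=0.\label{c5}
\end{align}
Together they take the form $M(x)p=0$, for a matrix field $M\in\C^\alpha$. So they
make sense for distributions of class $\C^{\alpha-1}$.

\begin{lemma}\label{lem_constr}
For every $m\geq1$, the distribution $P^m$ satisfies (\ref{c1})--(\ref{c4}). If
$P^{m+1}=0$, then it also satisfies (\ref{c5}).
\end{lemma}

\begin{proof}
By Theorem \ref{approx},
$|P^m_\ell[\partial_{i_1}u,\ldots,\partial_{i_m}u]|\leq C\ell^{m(2\alpha-1)}$,
which gives (\ref{c1}) in the limit. The symmetry of the Hessian means that
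$\sum_idx^i\wedge\partial\theta_\ell/\partial\xi^i=0$. Hence each $P^m_\ell$, and
so $P^m$, satisfies (\ref{c4}). Condition (\ref{c5}) is the limit of (\ref{dP}).

For the remaining two conditions, consider the function and the one-form:
$$\omega_0=|\partial_\xi u_\ell|^2-g(\xi,\xi),\qquad
\omega_1=\sum_i(\partial_\xi u_\ell\cdot\partial_iu_\ell)\,dx^i-g(\xi,\cdot).$$
Both are bounded by $C\ell^\alpha$, and:
$$\dn\omega_0=2\,\partial_\xi u_\ell\cdot\theta_\ell,\qquad
\dn\omega_1=-\sum_idx^i\wedge(\partial_iu_\ell\cdot\theta_\ell).$$
Let $T=P^{m-1}_\ell[a_2,\ldots,a_m]$. By (\ref{size}) and (\ref{dP}), we have
$|T|+|\dn T|\leq C\ell^{\alpha-1}$. Since $2\alpha-1>0$, for $q=0,1$:
$$\dn\omega_q\wedge T=\dn(\omega_q\wedge T)-(-1)^q\omega_q\wedge\dn T\longrightarrow0
\qquad\mbox{in distributions}.$$
Up to constant factors, the left hand sides are the expressions in (\ref{c2}) and
(\ref{c3}), formed with $P^m_\ell$ and $u_\ell$. Lemma \ref{lem_prod} identifies
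their limits and ends the proof.
\end{proof}

\section{The ellipticity of the constraints}\label{sec_alg}

The next lemma is pure linear algebra. It is where the rank condition is needed.

\begin{lemma}\label{lem_alg}
Assume (\ref{rk}) and let $1\leq m\leq k-1$. Suppose that $p\in\mathcal V^m$
satisfies (\ref{c1})--(\ref{c5}) at a point $x$, and that $\zeta\wedge p=0$ for
some covector $\zeta\neq0$. Then $p=0$.
\end{lemma}

\begin{proof}
{\bf 1.} After a linear change of coordinates, $\zeta=dx^n$. We work in the
exterior algebra with $2n$ anticommuting generators
$s^1,\ldots,s^n,t^1,\ldots,t^n$, and we identify $dx^i$ with $t^i$. Define:
$$Q=\sum_{i_1<\ldots<i_{m-1}}s^{i_1}\cdots s^{i_{m-1}}\,
p[\nu,\partial_{i_1}u,\ldots,\partial_{i_{m-1}}u].$$
It has degree $m-1$ in $s$, degree $m$ in $t$, and it is a homogeneous polynomial
in $\xi$. In view of (\ref{c1}), it suffices to show that $Q=0$. Conditions
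(\ref{c2}), (\ref{c3}), (\ref{c4}) with $\nu$ as one of the arguments give:
\begin{equation}\label{Q1}
\sum_i\xi^i\frac{\partial Q}{\partial s^i}=0,\qquad
\sum_it^i\frac{\partial Q}{\partial s^i}=0,\qquad
\sum_it^i\frac{\partial Q}{\partial\xi^i}=0.
\end{equation}
Taking $a_0=\nu$ and $a_j=\partial_{i_j}u$ in (\ref{c5}), and using (\ref{gauss}),
we get:
\begin{equation}\label{Q2}
\Big(\sum_{i,j}\Pi_{ij}\xi^it^j\Big)\Big(\sum_{i,j}\Pi_{ij}s^it^j\Big)Q=0.
\end{equation}

\medskip

{\bf 2.} We now reduce the problem to the hyperplane $H=\ker\zeta$. Write
$\xi=(y,\xi^n)$ with $y\in H$. From here on, all sums run over the indices
$1,\ldots,n-1$. Set:
\begin{gather*}
L=\sum\Pi_{ij}s^it^j,\qquad \lambda=\sum\Pi_{ij}y^it^j,\qquad
\iota=\sum y^i\frac{\partial}{\partial s^i},\\
b=\sum t^i\frac{\partial}{\partial s^i},\qquad
b^*=\sum s^i\frac{\partial}{\partial t^i},\qquad
\delta_s=\sum s^i\frac{\partial}{\partial y^i},\qquad
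\delta_t=\sum t^i\frac{\partial}{\partial y^i}.
\end{gather*}
Since $t^nQ=0$, we have $Q=t^n(F+s^nF')$, where $F$ and $F'$ contain neither $s^n$
nor $t^n$. Comparing the terms free of $s^n$ in (\ref{Q1}) and (\ref{Q2}) yields:
$$\xi^nF'=-\iota F,\qquad bF=0,\qquad\delta_tF=0,\qquad
\Big(\lambda+\xi^n\sum\Pi_{nj}t^j\Big)LF=0.$$
By the first identity, it is enough to prove that $F=0$. Suppose otherwise, and
let $G=G(y)\neq0$ be the coefficient of the lowest power of $\xi^n$ in $F$. Then
$G$ has degree $m-1$ both in $s$ and in $t$, it is a homogeneous polynomial in $y$
of some degree $d\geq0$, and:
\begin{equation}\label{G1}
bG=0,\qquad\delta_tG=0,\qquad\lambda LG=0.
\end{equation}

\medskip

{\bf 3.} The operators $b$ and $b^*$ are adjoint for the scalar product in which
the monomials in $s,t$ are orthonormal. Their commutator is the degree in $t$ minus
the degree in $s$, so it annihilates $G$. Hence $|b^*G|^2=|bG|^2=0$. Because
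$\delta_s=b^*\delta_t-\delta_tb^*$, it follows that $\delta_sG=0$. We apply
$\delta_s$ to the last identity in (\ref{G1}) and use $\delta_s\lambda=L$:
\begin{equation}\label{G2}
\delta_sG=0,\qquad L^2G=0.
\end{equation}
If $m=1$, then $G$ is a scalar, and $L^2\neq0$ since $\rank\Pi_{|H}\geq2$. This is a
contradiction. So let $m\geq2$.

\medskip

{\bf 4.} Fix $y\in H$ with $\Pi(y,y)=c\neq0$, and choose a $\Pi$-orthogonal basis of
$H$ whose first vector is $y$. In this basis:
$$\lambda=c\,t^1,\qquad L=c\,s^1t^1+L',\qquad\iota=\frac{\partial}{\partial s^1},$$
where $L'$ involves only the generators with indices greater than $1$. By
(\ref{rk}), $L'$ has rank at least $2k-4\geq2m-2$. Decompose:
$$G(y)=G_1+s^1G_2+t^1G_3+s^1t^1G_4,$$
with $G_1,\ldots,G_4$ free of $s^1,t^1$. The identity $\lambda LG=0$ says that
$L'G_1=0$ and $L'G_2=0$. The coefficient of $s^1t^1$ in $L^2G$ is
$2cL'G_1+(L')^2G_4$, so also $(L')^2G_4=0$. Now $G_2$ and $G_4$ have total degrees
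$2m-3$ and $2m-4$. By Lemma \ref{lem_lef}, both vanish, and therefore:
$$\iota G(y)=G_2+t^1G_4=0.$$
The admissible $y$ are dense in $H$, so $\iota G=0$ identically. Euler's formula
and (\ref{G2}) now give:
$$(d+m-1)\,G=(\delta_s\iota+\iota\delta_s)G=0.$$
As $m\geq2$, this contradicts $G\neq0$.
\end{proof}

\section{A proof of main theorems}

\noindent{\bf Proof of Theorem \ref{th1}.}

We work in a chart as in section \ref{sec_approx}. By Lemma \ref{lem_lim}, $P^k=0$.

\medskip

{\bf 1.} We claim that if $1\leq m\leq k-1$ and $P^{m+1}=0$, then
$P^m\in\C^\alpha$.

Let $d$ be the ordinary exterior derivative, acting on the coefficients of $P^m$
with $\xi$ fixed. It differs from $\dn$ by an operator of order zero with smooth
coefficients. By Lemmas \ref{lem_lim} and \ref{lem_constr}:
$$P^m\in\C^{\alpha-1},\qquad dP^m\in\C^{\alpha-1},\qquad M(x)P^m=0.$$
The symbol of $d$ is $p\mapsto\zeta\wedge p$. By Lemma \ref{lem_alg}, it is
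injective on $\ker M(x)$ for every $x$ and $\zeta\neq0$. The claim follows from
Theorem \ref{th_ell}. In particular, $P^m(x)$ satisfies (\ref{c1})--(\ref{c5}) at
every point $x$.

\medskip

{\bf 2.} We claim that if $2\leq m\leq k-1$ and $P^{m+1}=0$, then $P^m=0$.

By step 1, both $P^m$ and $\partial_\xi u$ are of class $\C^\alpha$. We may thus
apply the Leibniz rule of Lemma \ref{lem_prod} to the limiting form of
(\ref{prod}), and obtain:
\begin{equation}\label{lin}
(a\cdot\theta)\wedge P^m=0\qquad\mbox{for all } a\in\R^{n+1}.
\end{equation}
Suppose that the open set $\Omega=\{P^m\neq0\}$ is nonempty. Fix $a$ and consider
the symmetric tensor $Z=\nabla^2(a\cdot u)\in\C^{\alpha-1}$, for which
$Z\xi=a\cdot\theta$. We have $\dn(Z\xi)=a\cdot\rho$, and hence
$d(Z\xi)\in\C^{\alpha-1}$. We regard (\ref{lin}) as the linear constraint
$Z\xi\wedge P^m(x)=0$ on $Z$, whose coefficients are of class $\C^\alpha$.

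To check the ellipticity, let $x\in\Omega$ and $\zeta\neq0$, and let a symmetric
form $z$ satisfy:
$$\zeta\wedge z\xi=0,\qquad z\xi\wedge P^m(x)=0\qquad\mbox{for all }\xi.$$
The first identity gives $z=c\,\zeta\otimes\zeta$, and the second becomes
$c\,\zeta(\xi)\,\zeta\wedge P^m(x)=0$. If $c\neq0$, then $\zeta\wedge P^m(x)=0$, and
Lemma \ref{lem_alg} contradicts $x\in\Omega$. So $z=0$.

By Theorem \ref{th_ell}, $Z$ is continuous in $\Omega$. As $a$ is arbitrary,
$u\in\C^2(\Omega)$. Consequently, $\theta_\ell\to\theta$ locally uniformly in
$\Omega$, and $P^m$ is there the pointwise exterior product of components of
$\theta$. By (\ref{c1}) with $m=1$, we have $a\cdot\theta=(a\cdot\nu)(\nu\cdot\theta)$
for all $a$. These one-forms are mutually proportional, so $P^m=0$ in $\Omega$. This
is a contradiction, proving the claim.

\medskip

{\bf 3.} Applying step 2 with $m=k-1,\ldots,2$, we get $P^2=0$. Step 1 with $m=1$ now
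gives $\nabla^2u\in\C^\alpha$. Hence $u\in\C^2$ and $\nabla^2u=\Pi_u\,\nu$, for a
continuous symmetric form $\Pi_u$.

The rest is the classical argument. We apply $\dn$ to the identity
$\partial_iu\cdot\theta=0$ and use (\ref{gauss}):
\begin{equation}\label{gauss2}
\Pi_u\xi\wedge\Pi_uX=\Pi\xi\wedge\Pi X\qquad\mbox{for all }\xi,X.
\end{equation}
Let $\Pi\xi\neq0$. By (\ref{gauss2}), $\Pi_u\xi$ lies in every plane spanned by
$\Pi\xi$ and some $\Pi X$. Since $\rank\Pi\geq3$, it follows that
$\Pi_u\xi=\mu(\xi)\Pi\xi$ for a scalar $\mu(\xi)$. Moreover, $\mu(\xi)\mu(X)=1$
whenever $\Pi\xi$ and $\Pi X$ are independent. Using three independent covectors, we
see that $\mu$ is constant and equals $\pm1$. So $\Pi_u=\pm\Pi$ at each point. The sign
is constant by continuity, and after replacing $\nu$ with $-\nu$ if necessary,
$\Pi_u=\Pi$.

Let $O(x)\in O(n+1)$ map the coordinate tangent vectors of $S$ to
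$\partial_1u,\ldots,\partial_nu$, and $\vec n$ to $\nu$. Both frames solve the same
Gauss-Weingarten equations, so $O$ is constant and $u$ is a rigid motion in $B_1$. An
open piece of $S$ is not contained in a hyperplane, and hence it determines this rigid
motion uniquely. The theorem follows, because $S$ is connected.
\qed

\bigskip

\noindent{\bf Proof of Theorem \ref{th2}.}

We may assume that $\alpha<1$. To prove (i), take $k=\lfloor n/2\rfloor+1\geq3$. Then
$2k-2\leq n$, and $\alpha_k$ is the stated exponent. So {\bf (H1)} holds on the set
where $\Pi$ is definite, and Theorem \ref{th1} applies to each of its components. This
set contains any point of $S$ farthest from the origin. If $x\neq x'$ belong to one
component, then every solution satisfies $|u(x)-u(x')|=|x-x'|$. Its uniform distance
from the map $x\mapsto x/2$ is therefore at least $|x-x'|/4$.

To prove (ii), take $k=\lfloor n/2\rfloor\geq3$. Then $2k-1\leq n-1$, and again
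$\alpha_k$ is the stated exponent. Among the $2$-jets of immersions, those with $\Pi$ of
corank $c$ form a submanifold of codimension $c(c+1)/2$. By Thom's transversality
theorem \cite{GG}, for a residual set of embeddings the closed set
$\{\rank\Pi\leq n-2\}$ is a finite union of submanifolds of codimension at least $3$.
Its complement is open, dense and connected, and {\bf (H2)} holds there. We conclude by
Theorem \ref{th1} and the continuity of $u$.
\qed

\bigskip

\noindent{\bf Proof of Theorem \ref{th3}.}

If the statement fails for some $K$ and $\epsilon$, then there are
$h_j\in(0,h_0]$ and maps $y_j$ on $S^{h_j}$ which satisfy the assumptions with
$\delta=\delta_j\to0$, but not the conclusion. The gradient $\nabla y_j$ is bounded
independently of $j$ at some point, and hence everywhere. Thus the strains
$E_j=(\nabla y_j)^T\nabla y_j-\mathrm{Id}$ have uniformly bounded $\C^\alpha$ norms. For
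$x\in S$ and $r,h\in(0,h_0]$, we have:
$$|B(x,r)\cap S^h|\geq c\,r^n\min\{r,h\}\geq c'\,r^{n+1}|S^h|,$$
with $c,c'>0$ depending only on $S$ and $h_0$. It follows that:
$$|E_j(x)|\leq Cr^\alpha+Cr^{-(n+1)/2}\delta_j^{1/2},$$
so $E_j\to0$ uniformly on $S$. After subtracting constants and passing to a subsequence,
the restrictions $(y_j)_{|S}$ converge in $\C^1(S)$ to a solution $u\in\C^{1,\alpha}$ of
(\ref{iso}). By Theorem \ref{th1}, $u$ is a rigid motion on a dense subset of $S$, and so
on all of $S$. This contradicts the choice of $y_j$.
\qed

\section{Appendix A - Products of H\"older functions and distributions}

Let $\Delta_j$, $j\geq-1$, be the Littlewood-Paley blocks on $\R^n$. For a distribution
$f$ on an open set, we write $f\in\C^s$ if:
$$\sup_j2^{js}\|\Delta_j(\chi f)\|_{L^\infty}<\infty$$
for each smooth $\chi$ with compact support in this set. When $0<s<1$, this is local
H\"older continuity with exponent $s$. Differentiation maps $\C^s$ into $\C^{s-1}$. We
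say that $f_\ell\to f$ {\em boundedly} in $\C^s$, if $f_\ell\to f$ in distributions and the
above suprema are bounded uniformly in $\ell$.

We rely on the following standard estimate \cite[Section 2.8]{BCD}. For $s<0<\gamma+s$,
multiplication extends to a continuous bilinear map:
\begin{equation}\label{young}
\C^\gamma\times\C^s\longrightarrow\C^s.
\end{equation}

\begin{lemma}\label{lem_prod}
Let $1/2<\alpha<1$. If $a_\ell\to a$ boundedly in $\C^\alpha$ and $f_\ell\to f$ boundedly
in $\C^{\alpha-1}$, then $a_\ell f_\ell\to af$ boundedly in $\C^{\alpha-1}$. Also, for
$a,a'\in\C^\alpha$:
$$(aa')f=a(a'f),\qquad\partial_i(aa')=a\,\partial_ia'+a'\,\partial_ia.$$
\end{lemma}

\begin{proof}
The bound follows from (\ref{young}) with $\gamma=\alpha$ and $s=\alpha-1$. Bounded
convergence implies norm convergence, locally, for every smaller exponent. So the
convergence of products follows from (\ref{young}), with $\gamma<\alpha$ and
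$s<\alpha-1$ such that $\gamma+s>0$. The two identities hold for smooth functions, and
extend by mollification.
\end{proof}

\section{Appendix B - Elliptic systems with a H\"older continuous constraint}

The following is a variant of the Schauder estimates. We include the proof, since the
solution is initially only a distribution.

\begin{theorem}\label{th_ell}
Let $1/2<\alpha<1$ and let $\Omega\subset\R^n$ be open. Let $A=\sum_iA^i\partial_i$ have
constant real matrix coefficients, and let $M\in\C^\alpha$ be a real matrix field on
$\Omega$. Writing $A(\zeta)=\sum_i\zeta_iA^i$, assume that:
$$\ker A(\zeta)\cap\ker M(x)=\{0\}\qquad\forall x\in\Omega\quad\forall\zeta\in\R^n\setminus\{0\}.$$
If $F\in\C^{\alpha-1}$, $AF\in\C^{\alpha-1}$ and $MF=0$, then $F\in\C^\alpha$.
\end{theorem}

\begin{proof}
{\bf 1.} Multiplying $F$ by a cut-off function preserves the assumptions. We may thus
suppose that $F$ is supported inside a closed ball contained in $\Omega$. We extend $M$
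from this ball to $\R^n$, by composing it with the nearest point projection.

Fix $x_0\in\R^n$ and let $\chi\in\C_c^\infty(\R^n\setminus\{0\})$ equal $1$ on the support
of the symbol of $\Delta_0$. On the support of $\chi$, the matrix:
$$N(\zeta)=A(\zeta)^TA(\zeta)+M(x_0)^TM(x_0)$$
is positive definite, uniformly in $x_0$. Define the kernels $K$ and $K'$ by:
$$\widehat K=-i\chi N^{-1}A(\zeta)^T,\qquad\widehat{K'}=\chi N^{-1}M(x_0)^T.$$
They are bounded in the Schwartz class, uniformly in $x_0$. With
$K_j=2^{jn}K(2^j\cdot)$ and $K'_j=2^{jn}K'(2^j\cdot)$, we have for $j\geq0$:
$$\Delta_jF=2^{-j}K_j*\Delta_j(AF)+K'_j*\big(M(x_0)\Delta_jF\big).$$
Since $MF=0$, there holds $M(x_0)\Delta_jF=(M(x_0)-M)\Delta_jF+[M,\Delta_j]F$.
Evaluating at $x_0$ and taking the supremum, we obtain:
\begin{equation}\label{LP}
\|\Delta_jF\|_{L^\infty}\leq C2^{-j\alpha}\big(1+\|\Delta_jF\|_{L^\infty}\big)
+C\|[M,\Delta_j]F\|_{L^\infty}.
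\end{equation}

\medskip

{\bf 2.} For bounded $f$, the H\"older continuity of $M$ gives directly:
\begin{equation}\label{comm}
\|[M,\Delta_j]f\|_{L^\infty}\leq C2^{-j\alpha}\|f\|_{L^\infty}.
\end{equation}
We apply this to $f=\sum_{i\leq j+3}\Delta_iF$, which is bounded by $C2^{j(1-\alpha)}$.
For $i>j+3$ we have $\Delta_j\Delta_iF=0$, and only the frequencies of $M$ of order $2^i$
contribute to $\Delta_j(M\Delta_iF)$. The latter is therefore bounded by
$C2^{-i\alpha}2^{i(1-\alpha)}$. Summing over $i$, we get:
$$\|[M,\Delta_j]F\|_{L^\infty}\leq C2^{-j(2\alpha-1)}.$$
By (\ref{LP}), $\|\Delta_jF\|_{L^\infty}\leq C2^{-j(2\alpha-1)}$, so $F$ is bounded. We can
now use (\ref{comm}) with $f=F$, and (\ref{LP}) yields
$\|\Delta_jF\|_{L^\infty}\leq C2^{-j\alpha}$.
\end{proof}

\section{Appendix C - The Lefschetz lemma}

We recall two cases of the linear hard Lefschetz theorem.

\begin{lemma}\label{lem_lef}
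In an exterior algebra whose generators include $s^1,t^1,\ldots,s^r,t^r$, let
$L=\sum_{i=1}^rc_is^it^i$ with all $c_i\neq0$. Then multiplication by $L$ is injective in
degrees $q\leq r-1$, and multiplication by $L^2$ is injective in degrees $q\leq r-2$.
\end{lemma}

\begin{proof}
Rescaling $s^i$, we may take $c_i=1$. Expanding in monomials of the remaining generators,
we may also assume that there are none. Let $L^*$ be the adjoint of $L$. One checks,
separately for each pair $s^i,t^i$, that $L^*L-LL^*=r-q$ in degree $q$. Hence, for $G$ of
degree $q$:
$$|LG|^2=|L^*G|^2+(r-q)|G|^2,$$
which gives the first claim. If $q\leq r-2$ and $G\neq0$, then applying this identity to
$LG$ we find $|L^2G|\geq|L^*LG|$. The last quantity is positive, because
$\langle L^*LG,G\rangle=|LG|^2>0$.
\end{proof}

\end{document}
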